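\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym,fullpage}

\newcommand{\dem}{\noindent \textbf{Proof: }}
\newcommand{\findem}{\hfill $\square$\medskip}
\newcommand{\ite}{\noindent $\bullet$ }
\newcommand{\titre}[1]{\medskip\noindent \textbf{#1}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A surface law for Mayer's cluster integrals and smoothness of the Lee--Yang distribution at all subcritical temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
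\maketitle

\begin{abstract}
The $n$th coefficient of Mayer's series for the pressure of a gas is a signed sum over connected graphs with $n$ vertices. The droplet picture of condensation predicts that, at the condensation activity, the $n$th term is exponentially small in the surface area of a droplet of $n$ particles. We prove this upper bound for the nearest-neighbour lattice gas on $\ZZ^d$, for every $d\geq 2$ and every temperature below the critical one. It follows that the Lee--Yang zeros of the Ising model have a $C^\infty$ density on the whole unit circle. We also show that truncated correlations decay exponentially, uniformly up to this circle.
\end{abstract}

\section{Introduction}
Mayer \cite{Mayer} introduced cluster integrals in order to explain why a vapour condenses. The standard model of condensation is the \emph{lattice gas} on $\ZZ^d$, in which a site holds at most one particle and neighbouring particles attract each other with energy $4\beta kT$. Its Mayer function $f(x,y)$ equals $-1$ if $x=y$, equals $e^{4\beta}-1$ if $x$ and $y$ are neighbours, and vanishes otherwise. The pressure at activity $z$ is $P=kT\sum_{n\geq 1}b_nz^n$, where
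\begin{equation}\label{eq:bn}
b_n=\frac{1}{n!}\sum_{G\subseteq K_n\text{ connected}}w(G),\qquad w(G)=\sum_{x_1=0,\ x_2,\ldots,x_n\in\ZZ^d}\ \prod_{(i,j)\in G}f(x_i,x_j).
\end{equation}
Sums of this kind contain massive cancellations. Bernardi \cite{Bernardi} explained them by involutions for two hard-core gases, the discrete gas and the gas of rods on a line, neither of which condenses.

The lattice gas is equivalent to the Ising model at inverse temperature $\beta$. When $d\geq 2$ and $\beta$ exceeds the critical value $\beta_c$, it condenses at the activity $z_c=e^{-4d\beta}$ \cite{LY}. In the droplet picture of Mayer and Fisher \cite{Mayer,Fisher}, the term $b_nz_c^n$ stands for droplets of $n$ particles, so its size should be governed by their surface area $n^{(d-1)/d}$. On the other hand, Lee and Yang \cite{LY} showed that the zeros of the Ising partition function, in the variable $z/z_c$, lie on the unit circle. The numbers $-nb_nz_c^n$ are the Fourier coefficients of their limiting distribution $\mu$. This gives only $|b_n|z_c^n\leq 1/n$. It also shows that the droplet prediction concerns the regularity of $\mu$ at \emph{every} point of the circle, and hence the Ising model in an arbitrary imaginary field. Our purpose is to prove the following theorem, in which $m^*>0$ is the spontaneous magnetisation.

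\begin{thm}\label{thm:main}
Let $d\geq 2$ and $\beta>\beta_c$. There are constants $C,c>0$ such that the following holds.

\smallskip\noindent (a) For all $n\geq 1$,
\begin{equation}\label{eq:main}
|b_n|\,z_c^n~\leq~C\exp\big(-c\,n^{(d-1)/d}\big).
\end{equation}
(b) The measure $\mu$ has a $C^\infty$ density $g(\theta)$ on the unit circle. It satisfies $m^*\leq 2\pi g\leq 1/m^*$ and $|g^{(j)}|\leq C^{j+1}(j!)^{d/(d-1)}$ for all $j\geq 0$.

\smallskip\noindent (c) In any finite vessel $X\subset\ZZ^d$, and for any site-dependent complex activities with $|z_x|\leq z_c$, the partition function is nonzero and the occupation numbers satisfy $|\av{n_xn_y}-\av{n_x}\av{n_y}|\leq Ce^{-c|x-y|}$.
\end{thm}

To our knowledge, such control on the whole circle was available only for very large $\beta$, where contour expansions converge; see Biskup \emph{et al.}~\cite{BBCKK}. At other temperatures the density $g$ has been studied by series extrapolation \cite{KG}. For large $\beta$, Isakov \cite{Isakov} proved that the $j$th derivative of the pressure at $z_c$ is of order $(j!)^{d/(d-1)}$, up to exponential factors (see also \cite{FP}). In that regime, therefore, the exponent in \eqref{eq:main} cannot be improved and $g$ is not analytic. We do not determine the sign of $b_n$ or the best constant~$c$.

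Part (c) extends two known results. Lebowitz and Penrose \cite{LP} proved exponential decay for $|z|<z_c$, with a rate that vanishes as $|z|\to z_c$. Duminil-Copin, Goswami and Raoufi \cite{DGR} proved it at the real point $z=z_c$ for $d\geq 3$ and all $\beta>\beta_c$; a simpler proof appears in \cite{GPPS}. We use neither result, so we also obtain a new proof of the second.

The paper is organised as follows. Section~\ref{sec:review} recalls Mayer's theory for the lattice gas and some facts about zeros. In Section~\ref{sec:domination} we show, by deletion and contraction, that imaginary fields can only strengthen the effective coupling between two spins. In Section~\ref{sec:channels} we apply this to many disjoint thin subgraphs, and find zero-free regions extending beyond that of Lee and Yang. In Section~\ref{sec:walls} we deduce that distant activities have very little influence. In Section~\ref{sec:droplets} we group Mayer's graphs into droplets and prove Theorem~\ref{thm:main}.

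Here are our conventions. We fix $d\geq 2$ and $\beta>\beta_c$. The positive constants $c,C$ may change from line to line and depend only on $d$ and $\beta$, while $C_\eta$ may also depend on a parameter~$\eta$. Distances are taken in the sup norm, and $\La_r(y)$ is the cube of radius $r$ centred at $y$. We write $\partial\La$ for the outermost layer of sites of a cube $\La$. If $\ell$ is a power of 2, an \emph{$\ell$-cell} is a cube $\ell v+\{0,\ldots,\ell-1\}^d$ with $v\in\ZZ^d$. In geometric arguments a site is identified with the unit cube centred at it.

\section{Review of Mayer's theory for the lattice gas}\label{sec:review}
A \emph{ferromagnet} is a finite graph $G=(V,E)$, with multiple edges allowed, together with couplings $J_e\geq 0$. Given complex \emph{activities} $\bt=(t_x)_{x\in V}$, its partition function is
$$Z(\bt)=\sum_{A\subseteq V}\ \prod_{x\in A}t_x\prod_{e\text{ joining }A\text{ to }V\setminus A}e^{-2J_e}.$$
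Let $n_x$ be the indicator of $x\in A$, and put $\si_x=1-2n_x$ and $t_x=e^{-2h_x}$. Up to a nonzero factor, $Z$ is the Ising partition function with fields $h_x$. When $Z\neq 0$ we denote the normalised complex average by $\av{\cdot}$, and set $\av{\mA;\mB}=\av{\mA\mB}-\av{\mA}\av{\mB}$.

Let $\pi_S$ be the operation which sets the activities of a set $S$ to zero. We define $R_x$ by $Z=(1+R_x)\,\pi_xZ$, so that
$$m_x:=\av{\si_x}=\frac{1-R_x}{1+R_x}.$$
A \emph{ghost} is a vertex $o$ with $t_o=0$. Multiplying $t_x$ by $e^{-2\eta}$ has the same effect as joining $x$ to a ghost by an edge of coupling $\eta$.

\titre{Zeros.} We call a real vector $(u_x)$ a \emph{margin} of a polynomial if the polynomial has no zero in the polydisc $\{|t_x|<e^{u_x}\text{ for all }x\}$. We use three classical facts.

\smallskip
\ite The vector $0$ is a margin of every ferromagnet \cite{LY}. Since $R_x$ is linear in $t_x$, this gives $|R_x|\leq|t_x|$ on the open unit polydisc. In the same way, $|R_x|\leq 1$ on the polydisc of any margin.

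\ite If the multi-affine polynomials $\sum_AP_A\bt^A$ and $\sum_AQ_A\bt^A$ have margins $u$ and $u'$, then their \emph{Schur product} $\sum_AP_AQ_A\bt^A$ has margin $u+u'$. This is Asano contraction \cite{Asano,Ruelle}. In particular, if the edges of a ferromagnet are split among several subgraphs, then the margins of these subgraphs (extended by zero) add up to a margin of the whole.

\ite The margins of a polynomial $Z$ form a convex set, because the domain of convergence of the power series $1/Z$ is logarithmically convex.

\smallskip
We also use Hadamard's three circles theorem in the following form. If $F$ is analytic with $|F|\leq M$ on $|\zeta|<e^{b}$, and $|F|\leq\eps M$ on $|\zeta|\leq e^{-a}$, where $a,b>0$, then
\begin{equation}\label{eq:circles}
|F(\zeta)|\leq M\eps^{\,b/(a+b)}\qquad\text{for }|\zeta|\leq 1.
\end{equation}

\titre{The lattice gas.} For a finite set $X\subset\ZZ^d$, let $Z_X(\bt)$ be the partition function of any large cube containing $X$ in its interior, with couplings $\beta$ and with activities zero outside $X$. If $A$ spans $e(A)$ edges, then $2d|A|-2e(A)$ edges leave $A$. Hence $Z_X$ is the grand canonical partition function of the lattice gas in the vessel $X$ with activities $z_x=z_ct_x$. Mayer's theorem reads
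\begin{equation}\label{eq:mayer}
\log Z_X(\bt)=\sum_{n\geq 1}\frac{z_c^n}{n!}\sum_{x_1,\ldots,x_n\in X}t_{x_1}\cdots t_{x_n}\sum_{G\subseteq K_n\text{ connected}}\ \prod_{(i,j)\in G}f(x_i,x_j).
\end{equation}
Every monomial in this series has a connected support, and its coefficient does not depend on $X$. Logarithms of partition functions are always continued from $\bt=0$.

Now take a cube $\La$ with all activities equal to $t$. Only boundary terms distinguish its expansion from \eqref{eq:mayer}, so the coefficient of $t^n$ in $|\La|^{-1}\log Z$ tends to $b_nz_c^n$ as $\La$ grows. The zeros of $Z$ lie on the unit circle, and factorising $Z$ shows that their distribution converges to the measure $\mu$ given by
\begin{equation}\label{eq:fourier}
\int e^{\pm in\theta}\,d\mu(\theta)=-n\,b_nz_c^n\qquad(n\geq 1).
\end{equation}

\section{Imaginary fields and deletion--contraction}\label{sec:domination}
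This section contains the inequality through which probability enters the proof. Ding, Song and Sun \cite{DSS} showed that real fields of arbitrary signs can only reduce the influence of one spin on another. We need the opposite statement for imaginary fields. Our induction is inspired by theirs.

Consider a ferromagnet with a ghost $o$ and another vertex $x$. Write $Z=Z_0+t_xZ_1$, where $Z_0$ and $Z_1$ are polynomials in the remaining activities. Let $\one$ be the point where all these activities equal~1.

\begin{lemma}\label{lem:domination}
On the closed unit polydisc, $\displaystyle\frac{|Z_1(\bt)|}{Z_1(\one)}\leq\frac{|Z_0(\bt)|}{Z_0(\one)}$.
\end{lemma}

\dem We use induction on the number of edges. If $x$ has no neighbour other than $o$, then $Z_1$ is a constant multiple of $Z_0$. Otherwise, choose an edge $e=(x,v)$ with $v\neq o$ and put $\la=e^{-2J_e}$. We may assume $\la<1$.

\ite We first reduce to an inequality in one variable. In the graph $G-e$, let $Z_{ij}$ be the coefficient of $t_x^it_v^j$, and let $\psi_{ij}=Z_{ij}(\bt)/Z_{ij}(\one)$. Apply the induction hypothesis to the three graphs obtained from $G-e$ by identifying two of the vertices $o,x,v$. This gives $|\psi_{ij}|\leq|\psi_{00}|$. If $\psi_{00}=0$ there is nothing to prove, so by homogeneity we may take $\psi_{00}=1$. Put
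$$s=\frac{Z_{01}(\one)}{Z_{00}(\one)},\qquad r=\frac{Z_{10}(\one)}{Z_{11}(\one)},\qquad\rho=\frac{1+\la r}{1+\la s}.$$
In $G-e$ at the point $\one$, the law of $(\si_x,\si_v)$ is $\frac14(1+\av{\si_x}\si_x+\av{\si_v}\si_v+\av{\si_x\si_v}\si_x\si_v)$. Therefore Griffiths' first inequality gives $s\leq 1$, and his second inequality $\av{\si_v}\geq\av{\si_x}\av{\si_x\si_v}$ gives $s\leq r$. We must show that
\begin{equation}\label{eq:onevar}
|\la r\psi_{10}+\psi_{11}t_v|~\leq~\rho\,|1+\la s\psi_{01}t_v|.
\end{equation}
By the maximum principle it suffices to treat $|t_v|=1$. With $\la$ replaced by 1, Inequality \eqref{eq:onevar} holds for all such $t_v$, by the induction hypothesis for $G-e$.

\ite We now eliminate $t_v$. Let $a=|\psi_{01}|$, $p=|\psi_{10}|$ and $q=|\psi_{11}|$, and let $2\varphi$ be the angle between $\psi_{01}$ and $\overline{\psi_{10}}\psi_{11}$. Put $X=\rho$, $X'=\rho\la sa$, $Y=q$ and $Y'=\la rp$. Squaring shows that \eqref{eq:onevar} holds on the whole circle if and only if
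$$X^2+X'^2-Y^2-Y'^2~\geq~2\,|XX'e^{2i\varphi}-YY'|.$$
Since $X\geq X'$, this is equivalent to the conjunction of $X-Y\geq|X'-Y'|$, $~X+Y\geq X'+Y'$ and
$$\big[(X-Y)^2-(X'-Y')^2\big]\big[(X+Y)^2-(X'+Y')^2\big]~\geq~16\,XX'YY'\sin^2\varphi.$$
After dividing the last inequality by $\la^2\rho^2$, these conditions become
\begin{equation}\label{eq:UV}
U_+,\,U_-,\,U_0\geq 0\qquad\text{and}\qquad U_+U_-U_0\geq 16\,rsapq\,\sin^2\varphi,
\end{equation}
where
$$U_\pm=\frac{r-s}{1+\la s}+\frac{1-q}{\la}\pm(\rho sa-rp),\qquad U_0=\Big(1+\frac q\rho\Big)^2-\Big(\la sa+\frac\la\rho\,rp\Big)^2.$$

\ite Finally, we let $\la$ vary in $(0,1]$. We have $\rho'=(r-s)/(1+\la s)^2\geq 0$, and $\la/\rho$ is increasing. Hence $U_0$ is nonincreasing. Moreover $U_\pm'\leq-s\rho'\pm sa\rho'\leq 0$, because $q\leq 1$ and $a\leq 1$. The right-hand side in \eqref{eq:UV} does not depend on $\la$. Since \eqref{eq:UV} holds at $\la=1$, it holds for all $\la\in(0,1]$.
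\findem

Let $m$ be the value of $\av{\si_x}$ when all activities other than that of the ghost equal 1. Lemma~\ref{lem:domination} says that
\begin{equation}\label{eq:R}
|R_x(\bt)|~\leq~|t_x|\,\frac{1-m}{1+m}
\end{equation}
whenever the other activities lie in the open unit disc. Thus the vector equal to $\log\frac{1+m}{1-m}$ at $x$ and to 0 elsewhere is a margin.

For the lattice gas in a vessel $X$, the sites outside $X$ form a ghost and $m\geq m^*$. Hence
\begin{equation}\label{eq:Rstar}
|R_x|\leq\frac{1-m^*}{1+m^*}<1.
\end{equation}
Removing the sites one at a time gives $|Z_X|\geq c^{|X|}$. So $Z_X$ has no zero in the \emph{closed} unit polydisc.

\section{Zero-free regions and channels}\label{sec:channels}
Inequality \eqref{eq:R} lets one activity leave the unit disc. To let many activities do so at once, we connect their sites to the ghost through disjoint subgraphs.

\titre{Channels.} A \emph{channel} from a site $x$ is a sequence of cells $B_1\ni x,B_2,\ldots,B_N$, of sides $\ell_1,\ldots,\ell_N$. Two consecutive cells either have the same side and share a face, or are nested with sides in ratio 2. We view a channel as a ferromagnet. The edges inside its cells and across the shared faces have coupling $\beta$. In addition, each site of one face of $B_N$ is joined to a ghost with coupling $\eta>0$.

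\begin{lemma}\label{lem:channel}
There is $c_0>0$, depending only on $d$ and $\beta$, with the following property. If a channel from $x$ satisfies
$$\sum_i\exp(-c_0\ell_i^{d-1})\leq c_0\qquad\text{and}\qquad\eta\,\ell_N^{d-1}\geq 1,$$
then the vector equal to $c_0$ at $x$ and to 0 elsewhere is a margin of the channel.
\end{lemma}

\dem By \eqref{eq:R} it suffices to show $m\geq c$. Now $m$ is the probability that $x$ is connected to the ghost in the Fortuin--Kasteleyn (FK) representation \cite{Grimmett}. We use the following theorem, due to Pisztora \cite[Theorem 1.2]{Pisztora} and Bodineau \cite{Bodineau} for $d\geq 3$, and to Couronn\'e and Messikh \cite{CM} for $d=2$. There is $\vartheta>0$ such that, for each $\eps>0$, there is $c>0$ with this property: for large $\ell$, under the FK measure on a cube of side $\ell$ with any boundary condition, with probability at least $1-\exp(-c\ell^{d-1})$ one cluster of the cube has at least $\vartheta\ell^d$ sites and every other has fewer than $\eps\ell^d$.

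We take $\eps=2^{-d}\vartheta$ and call the cube \emph{good} when this event occurs. A cluster of a cube is \emph{large} if it has at least $\vartheta\ell^d$ sites. We first work with the FK measure of the channel without its ghost edges.

\ite If two good cubes are nested with sides in ratio 2, then so are their large clusters nested. Between two cells which share a face, insert the cube of the same side centred on that face, and a cube of half the side in each of the two overlaps. If all cells and inserted cubes are good, then the large clusters of $B_1$ and $B_N$ are connected. The probability that this fails tends to 0 with $c_0$.

\ite Any given site of a cell $B$ lies in a large cluster of $B$ with probability at least $c$. Indeed, consider the nested cells containing this site, from a fixed large side up to $B$. They are all good with probability at least $1/2$, and then the smallest one meets a large cluster of $B$. This last event is increasing. By the FKG inequality, also requiring all edges of the smallest cell to be open costs only a constant factor.

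\ite By the previous point, each of the following increasing events has probability at least $c$: the site $x$ lies in a large cluster of $B_1$; at least $c\ell_N^{d-1}$ sites of the distinguished face lie in large clusters of $B_N$. By the FKG inequality and the first point, if $c_0$ is small then $x$ is connected to $c\ell_N^{d-1}$ sites of that face with probability at least $c$. The FK measure with ghost edges dominates the one in which these edges are added independently with probability $\tanh\eta$. Since $1-\tanh\eta\leq e^{-\eta}$ and $\eta\ell_N^{d-1}\geq 1$, we get $m\geq c$.
\findem

\titre{Wall systems.} In the next section we shall cut the lattice along surfaces, so we need a class of ferromagnets which is stable under cutting. Let $\eta>0$ and let $W$ be a large power of 2. Let $\Om$ be a cube of side at most $e^{\sqrt W}$ which is a union of $W$-cells. A \emph{wall system} on $\Om$ is obtained by declaring some of the faces between adjacent $W$-cells to be \emph{walls}. The edges across walls have arbitrary couplings in $[0,\beta]$, and all other edges have coupling $\beta$.

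The endpoints of the edges across walls and the sites of $\partial\Om$ are called \emph{damped}. A vector $\bt$ is \emph{admissible} if $|t_x|<e^{-2\eta}$ at damped sites and $|t_x|<1$ elsewhere.

A \emph{$j$-shell} around a site $y$ is a set of sites $x\in\Om$ with $2^j\leq|x-y|<2^{j+1}$ which is covered by $4d$ coordinate hyperplanes, each at distance at least $2^j$ from $y$.

\begin{lemma}\label{lem:shells}
There is $c_1>0$, independent of $\eta$, such that the following holds when $j_0$ and $W$ are large enough in terms of $\eta$. In a wall system, let $\Sigma_j$, $j\geq j_0$, be $j$-shells around a site $y\in\Om$. Take an admissible vector and, for each $j$, multiply its entries on $\Sigma_j$ by a number $\zeta_j$ with $|\zeta_j|\leq e^{c_1/j}$. Then $Z\neq 0$ and $|R_y|\leq 1$.
\end{lemma}

\dem We represent the damping by ghost edges of coupling $\eta$. We must then show that the vector equal to $c_1/j$ on each $\Sigma_j$ and to 0 elsewhere is a margin.

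\ite We first build a random channel from each $x\in\Sigma_j$. Let $\ell(i)$ be the least power of 2 such that $c_0\ell(i)^{d-1}\geq i$. For large $W$ we have $\ell(i)\leq W$ whenever $2^i\leq e^{\sqrt W}$. Choose a uniform point in the unit cube of $x$. From this point, follow the ray pointing away from $y$ until it meets a wall or the boundary of $\Om$. While the distance to $y$ lies in $[2^i,2^{i+1})$, record the $\ell(i)$-cells visited by the ray.

Almost surely these cells form a channel, which uses no edge across a wall and ends on a face of damped sites. At most $C2^i$ cells are recorded at stage $i$. Since $\sum 2^ie^{-i}<\infty$, Lemma~\ref{lem:channel} applies when $j_0$ is large.

\ite We now extract a disjoint family. Select each $x\in\Sigma_j$ independently with probability $\eps/j$. Keep a selected site $x\in\Sigma_j$ unless its channel meets the channel of another selected site in some $\Sigma_i$ with $i\leq j$. The kept channels are pairwise disjoint.

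Such a meeting forces the angle between the two rays to be at most $C\ell(j)2^{-j}$. A cone with apex $y$ and this aperture meets the unit cubes of $\Sigma_i$ in a volume at most $C(\ell(j)2^{i-j})^{d-1}$. Given the ray of $x$, the expected number of meetings is therefore at most
$$C\,\ell(j)^{d-1}\sum_{1\leq i\leq j}\frac{\eps}{i}\,2^{-(j-i)(d-1)}~\leq~C\eps.$$
We choose $\eps$, in terms of $d$ and $\beta$ only, so that this is at most $1/2$. Each $x\in\Sigma_j$ is then kept with probability at least $\eps/(2j)$.

\ite By Lemma~\ref{lem:channel} and the Schur product, $c_0$ times the indicator of the kept sites is a margin. By convexity its expectation is also a margin. We can thus take $c_1=c_0\eps/2$.
\findem

\section{Influence of distant activities and diffusion of phases}\label{sec:walls}
For given $\eta$ and $W$, define
$$\delta(r)=\sup|R_y(\bt)-R_y(\bt')|.$$
The supremum is over all wall systems, all sites $y$, and all admissible $\bt,\bt'$ which agree on $\La_r(y)$. The function $\delta$ is nonincreasing. We first show that it tends to zero, and then that this decay improves itself.

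\begin{lemma}\label{lem:slow}
For all $r\geq 2$ we have $\delta(r)\leq C_\eta(\log r)^{-c_1}$, uniformly in large $W$.
\end{lemma}

\dem For $j_0\leq j\leq\log_2r$, multiply both $\bt$ and $\bt'$ by $\zeta_j$ on the sites at distance $2^j$ from $y$. Let $F$ be the resulting difference between the two values of $R_y$. By Lemma~\ref{lem:shells}, $F$ is analytic and bounded by 2 on the polydisc $|\zeta_j|<e^{c_1/j}$. It vanishes as soon as one $\zeta_j$ is zero, because an empty shell separates $y$ from the sites where $\bt\neq\bt'$. The Schwarz lemma, applied in each variable, gives $|F(1,\ldots,1)|\leq 2\exp(-\sum_jc_1/j)$.
\findem

\titre{Cutting a wall.} The next lemma replaces correlation inequalities, which are unavailable for complex weights. Its constant does not depend on the size of the cut. The idea is that a change of couplings acts on averages as a real diffusion of the phases of the activities. The usual interpolation along a diffusion \cite{BE} can then be applied.

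\begin{lemma}\label{lem:cut}
Consider a ferromagnet on $V=V_1\sqcup V_2$ with degrees at most $2d$ and couplings at most $\beta$. Let $\Sigma$ be the set of endpoints of the edges between $V_1$ and $V_2$. Suppose that $|t_x|<1$ on $V$ and $|t_u|\leq e^{-2\eta}$ on $\Sigma$. If $\mA$ is a function of the spins of $V_1$ and $\mB$ is a function of the spins of $V_2$, then
$$|\av{\mA;\mB}|~\leq~C_\eta\,\sup\Big(\sum_{u\in\Sigma}|\av{\mA;\si_u}|\Big)\Big(\max_{u\in\Sigma}|\av{\mB;\si_u}|\Big).$$
The supremum is over the systems obtained by changing the phases of the activities on $\Sigma$ and multiplying the couplings between $V_1$ and $V_2$ by some $\tau\in[0,1]$.
\end{lemma}

\dem By continuity we may assume $t_u\neq 0$ on $\Sigma$. Keep the real parts of the fields $h_u$, $u\in\Sigma$, fixed, and let their imaginary parts $\theta_u$ range over a torus. Since $|R_u|\leq e^{-2\eta}$, the number $\nu_u=\mathrm{Re}\,m_u$ lies between $\tanh\eta$ and $\coth\eta$.

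\ite Let $a$ be the average of any fixed function of the spins, and write $\partial_u=\partial/\partial h_u$. For an edge $e=(u,v)$, direct differentiation and the identity $\si_u^2=1$ give
$$\frac{\partial a}{\partial J_e}=\partial_u\partial_va+m_v\partial_ua+m_u\partial_va,\qquad\partial_u^2a+2m_u\partial_ua=0,\qquad\partial_v^2a+2m_v\partial_va=0.$$
From the first right-hand side, subtract the two vanishing expressions multiplied by $\nu_v/(2\nu_u)$ and $\nu_u/(2\nu_v)$ respectively. The coefficient of $\partial_ua$ becomes $m_v-\nu_vm_u/\nu_u$, which is purely imaginary, and likewise for $\partial_va$. Since $\partial_u=-i\,\partial/\partial\theta_u$, we obtain
$$\frac{\partial a}{\partial J_e}=\frac{1}{2\nu_u\nu_v}\Big(\nu_v^2\frac{\partial^2a}{\partial\theta_u^2}-2\nu_u\nu_v\frac{\partial^2a}{\partial\theta_u\partial\theta_v}+\nu_u^2\frac{\partial^2a}{\partial\theta_v^2}\Big)+\gamma\frac{\partial a}{\partial\theta_u}+\gamma'\frac{\partial a}{\partial\theta_v},$$
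where $\gamma$ and $\gamma'$ are real. Summing over the edges of the cut, with weights $J_e$, gives $\partial a/\partial\tau=\mL a$. The operator $\mL$ is the same for all averages $a$. It has real coefficients, a positive semidefinite second-order part, and no term of order zero.

\ite Apply this to $a=\av{\mA}$, to $b=\av{\mB}$ and to $\av{\mA\mB}$. The covariance $\chi=\av{\mA\mB}-ab$ then satisfies $\partial\chi/\partial\tau=\mL\chi+S$, where
$$S=\sum_{e=(u,v)}\frac{J_e}{\nu_u\nu_v}\Big(\nu_v\frac{\partial a}{\partial\theta_u}-\nu_u\frac{\partial a}{\partial\theta_v}\Big)\Big(\nu_v\frac{\partial b}{\partial\theta_u}-\nu_u\frac{\partial b}{\partial\theta_v}\Big).$$
At $\tau=0$ we have $\chi=0$. The parabolic maximum principle on the torus, applied to $\mathrm{Re}(e^{i\varphi}\chi)$ for each $\varphi$, gives $|\chi|\leq\sup|S|$ at $\tau=1$. Finally, $\partial a/\partial\theta_u=i\av{\mA;\si_u}$ and $\partial b/\partial\theta_u=i\av{\mB;\si_u}$.
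\findem

\titre{Self-improvement.} From now on we fix $\eta=c_1/240$. This is legitimate because $c_1$ does not depend on $\eta$.

\begin{lemma}\label{lem:fast}
If $W$ is large enough, then $\delta(r^2)\leq\delta(r)^{16}$ for all $r\geq W$. Consequently,
\begin{equation}\label{eq:fast}
\delta(r)\leq\exp\Big(-\Big(\frac{\log r}{2\log W}\Big)^4\Big)\qquad\text{for all }r\geq W.
\end{equation}
\end{lemma}

\dem Fix $\Om$ and $y$, and let $j$ range over the integers with $8r\leq 2^j\leq r^2/2$. There are $N\geq\log_2r-5$ of them. Let $Q_j$ be the smallest union of $W$-cells containing $\La_{2^j}(y)$, and let $\Sigma_j$ be the set of endpoints of the edges of $\Om$ leaving $Q_j$. Then $\Sigma_j$ is a $j$-shell, at distance more than $r$ from $\Sigma_{j+1}$.

A \emph{system of type $j$} is a wall system whose walls include the faces bounding each $Q_i$, $i\leq j$, inside $\Om$, together with an admissible vector such that $|t_x|<e^{-6\eta}$ on $\Sigma_i$ for $i<j$, and $|t_x|<e^{-4\eta}$ on $\Sigma_j$. Let $D_j\leq 2$ be the supremum of $|(1-\pi_{\Sigma_j})R_y|$ over such systems.

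\ite We first prove that \emph{$D_{j+1}\leq C\delta(r)D_j$}. Take a system of type $j+1$, and multiply the activities on $\Sigma_{j+1}$ by $s\in(0,1]$. The ratio $R_y$ is the average of $\mA=t_y\exp(-2\sum_vJ_{(y,v)}\si_v)$ in the system where the activity of $y$ is set to zero. In that system,
$$\frac{dR_y}{ds}=\av{\mA;\mB},\qquad\text{where }\mB=\frac1s\sum_{x\in\Sigma_{j+1}}n_x.$$
We apply Lemma~\ref{lem:cut} with $V_1=Q_j\cap\Om$. All the systems in its supremum are again of type $j+1$.

To bound the first factor, add to each field $h_u$, $u\in\Sigma_j$, a complex number of modulus less than $\eta$. The result is a system of type $j$, so $R_y$ stays within $D_j$ of the constant $\pi_{\Sigma_j}R_y$. Cauchy's estimate, in a direction which aligns the phases of the derivatives, gives $\sum_{u\in\Sigma_j}|\av{\mA;\si_u}|\leq D_j/\eta$.

To bound the second factor, note that $\av{\mB;\si_u}=dm_u/ds$. For complex $s$ with $|s|<e^{2\eta}$ the vector remains admissible. For $u\in\Sigma_j$, the ratio $R_u$ therefore varies by at most $\delta(r)$ on this disc. Since $|R_u|\leq e^{-2\eta}$, Cauchy's estimate gives $|\av{\mB;\si_u}|\leq C\delta(r)$. Integrating over $s$ proves the claim.

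\ite Now take any wall system, and admissible vectors $\bt,\bt'$ which agree on $\La_{r^2}(y)$. Multiply both by the same number $\zeta$ on all the shells $\Sigma_j$, and let $F(\zeta)$ be the difference between the two values of $R_y$.

For $|\zeta|\leq e^{-6\eta}$ we may declare the faces bounding all the $Q_j$ to be walls. The two values of $R_y$ coincide when the last shell is emptied, so the first point gives $|F(\zeta)|\leq 4(C\delta(r))^{N-1}$. For $|\zeta|<e^{b}$, with $b=c_1/(2\log_2r)$, Lemma~\ref{lem:shells} applied to the original wall system gives $|F(\zeta)|\leq 2$. By \eqref{eq:circles},
$$\delta(r^2)\leq 4\,(C\delta(r))^{(N-1)b/(b+6\eta)}.$$
Since $c_1/(12\eta)=20$, the exponent exceeds 17 for large $r$. By Lemma~\ref{lem:slow}, $\delta(r)$ is as small as we wish when $r\geq W$ and $W$ is large. Hence $\delta(r^2)\leq\delta(r)^{16}$.

\ite Starting from $\delta(W)\leq 1/e$, we get $\delta(W^{2^i})\leq\exp(-16^i)$. This implies \eqref{eq:fast} by monotonicity.
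\findem

\titre{Removing the damping.} The last lemma of this section shows that an empty cell nearby can replace the damping on the boundary.

\begin{lemma}\label{lem:local}
Let $L$ be a large power of $2$, and let $\La$ be a cube made of $7^d$ $L$-cells, with couplings $\beta$. Let $B$ be a cell adjacent to the central cell $B_0$. If $\bt$ lies in the open unit polydisc and vanishes on $B_0$, then the partition function $Z$ of $\La$ satisfies
$$|(1-\pi_{\partial\La})(1-\pi_B)\log Z|\leq 1/L.$$
\end{lemma}

\dem Let $\ell$ be the least power of 2 such that $c_0\ell^{d-1}\geq 2\log L$. From a generic point in the unit cube of a site $x\notin B_0$, follow the segment towards the centre of $B_0$. Record the $\ell$-cells visited before $B_0$ is reached. They form a channel whose ghost edges are the edges into $B_0$, and Lemma~\ref{lem:channel} applies to it.

This has two consequences. First, $|R_y|\leq e^{-c_0}$ for $y\in B$. Second, the channels from two sites of $\partial\La$ are disjoint unless these sites are within distance $C\ell$. So $\partial\La$ splits into at most $C\log L$ classes, each with pairwise disjoint channels. By the Schur product and convexity, the vector equal to $c/\log L$ on $\partial\La$ and to 0 elsewhere is a margin of $\pi_{B_0}Z$.

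Fix $y\in B$, multiply the activities on $\partial\La$ by $\zeta$, and let $F(\zeta)=(1-\pi_{\partial\La})R_y$. We have just seen that $|F|\leq 2$ for $|\zeta|<e^{c/\log L}$. For $|\zeta|\leq e^{-2\eta}$ we regard $\La$ as a wall system without walls, with $W$ of order $(\log L)^2$, and get $|F|\leq\delta(L)$. By \eqref{eq:circles} and \eqref{eq:fast},
$$|F(1)|\leq 2\exp\big(-c(\log L)^3/(\log\log L)^4\big)\leq L^{-d-2}.$$
Emptying the sites of $B$ one at a time expresses $(1-\pi_B)\log Z$ as a sum of $L^d$ terms $\log(1+R_y)$. Each of them changes by at most $CL^{-d-2}$ under $\pi_{\partial\La}$.
\findem

\section{Pressure at the condensation activity and droplets}\label{sec:droplets}
In this section, \emph{cell} means $L$-cell, for a large $L$ to be fixed below. Sizes of unions of cells are counted in cells.

\titre{Droplets.} A finite union of cells is \emph{full} if its complement is connected, and it is a \emph{droplet} if it is nonempty, full and connected. The \emph{surface} $\Gamma=\Gamma(H)$ of a droplet $H$ is the set of its cells which share a face with the complement.

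The surface determines $H$, and it is connected if diagonal contacts are allowed \cite{Timar}. Hence at most $K^\gamma$ droplets with $|\Gamma|=\gamma$ contain a given cell, where $K$ depends only on $d$. Every axis-parallel line of cells which meets $H$ also meets $\Gamma$. So the Loomis--Whitney inequality gives $|\Gamma|\geq|H|^{(d-1)/d}$.

To each monomial of Mayer's series \eqref{eq:mayer} we associate a droplet, by taking the cells met by its support and filling the holes. This droplet is $H$ exactly when the support lies in $H$ and meets every cell of $\Gamma(H)$. The sum of the terms associated with $H$ is therefore
\begin{equation}\label{eq:Phi}
\Phi_H=\prod_{B\in\Gamma(H)}(1-\pi_B)\,\log Z_H,\qquad\text{and}\qquad\log Z_X=\sum_{H\subseteq X}\Phi_H\quad\text{for full }X.
\end{equation}
By \eqref{eq:Rstar}, each $\Phi_H$ is analytic in a neighbourhood of the closed unit polydisc.

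\begin{lemma}\label{lem:peierls}
For every $\eps>0$, one can choose $L$ so that $|\Phi_H|\leq\eps^{|\Gamma|}$ on the closed unit polydisc, for all droplets with $|\Gamma|>17^d$.
\end{lemma}

\dem By continuity it suffices to treat the open polydisc. Choose $M\geq 17^{-d}|\Gamma|$ cells $B_1,\ldots,B_M$ of $\Gamma$ whose centres are at least $9L$ apart. Note that $M\geq 2$. Let $\La_i$ be the cube of $7^d$ cells centred at a neighbour of $B_i$ outside $H$, and let $Z^{(i)}$ be its partition function. The cubes $\La_i$ are disjoint, and their central cells have zero activities.

\ite We introduce a parameter which switches off the cell $B_i$. Let $\kappa_i$ be the value of $Z^{(i)}/\pi_{B_i}Z^{(i)}$ when the activities on $\partial\La_i$ are zero. By Lemma~\ref{lem:local},
$$\xi_iZ^{(i)}+(1-\xi_i)\,\kappa_i\,\pi_{B_i}Z^{(i)}~=~\kappa_i\,\pi_{B_i}Z^{(i)}\cdot\big(1+\xi_i(e^{\omega_i}-1)\big),\qquad\text{with }|\omega_i|\leq 1/L.$$
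This is nonzero for $|\xi_i|\leq L/2$. When the activities of $\La_i\setminus\partial\La_i$ are fixed, the left-hand side is a multi-affine polynomial in those of $\partial\La_i$. Take the Schur product of these $M$ polynomials with the partition function of the edges lying in no $\La_i$. This shows that
$$\mZ(\xi)=\prod_{i=1}^M\big(\xi_i+(1-\xi_i)\kappa_i\pi_{B_i}\big)\,Z_H$$
is nonzero whenever all $|\xi_i|\leq L/2$.

\ite Define $\log\mZ$ by continuation from $\bt=0$, where $\mZ=1$. As $\mZ$ is affine in each $\xi_i$, its logarithm varies by at most $2M$ on the polydisc $|\xi_i|\leq L/4$. By Cauchy's estimate, the derivative $\partial_{\xi_1}\cdots\partial_{\xi_M}\log\mZ$ is bounded by $2M(5/L)^M$ on $[0,1]^M$. Its integral over $[0,1]^M$ equals $\prod_i(1-\pi_{B_i})\log Z_H$, because the terms $\log\kappa_i$ cancel when $M\geq 2$.

Each remaining factor $1-\pi_B$ in \eqref{eq:Phi} at most doubles the supremum norm. Thus $|\Phi_H|\leq 2^{|\Gamma|}\cdot 2M(5/L)^M$, which is at most $\eps^{|\Gamma|}$ for large $L$.
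\findem

\titre{Crossing the circle.} We now give all sites of a droplet the same activity $t$. The \emph{level} of a droplet is the least $j\geq 0$ such that $|H|\leq 2^{dj}$. Put $s_j=2^{(d-1)j}$. A droplet of level $j\geq 1$ has $|\Gamma|\geq s_{j-1}$. We fix $\eps$, and then $L$, so that $\eps_1=2\eps^{1/3}$ satisfies $K\eps_1<1/2$ and
\begin{equation}\label{eq:sum}
\sum_{H\supseteq B,\ H\text{ of level }j}\eps_1^{|\Gamma(H)|}~\leq~e^{-20s_j}\qquad\text{for every cell }B\text{ and every }j\geq 1.
\end{equation}
The next lemma is proved by induction on the volume, as is customary for contours at low temperature \cite{Isakov,FP}.

\begin{lemma}\label{lem:beyond}
There are $j_1$ and $a>0$ such that, for every droplet $H$ of level $j\geq j_1$, the function $\Phi_H(t)$ extends analytically to the disc $|t|<\exp(a2^{-j})$ and satisfies $|\Phi_H|\leq\eps_1^{|\Gamma|}$ there.
\end{lemma}

\dem We choose $j_1$ large, and then $a$ small. Up to translation there are finitely many droplets of level less than $j_1$. Their functions $\Phi_H$ are analytic on a fixed disc of radius greater than 1. On this disc, the sum of $|\Phi_H'|$ over those which contain a given cell is at most a constant $C_*$, independent of $a$.

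Let $j\geq j_1$, assume the lemma for smaller levels, and put $\tau=a2^{-j}$. For a full set $X$ with $|X|\leq 2^{dj}$, define
$$E_X=\sum_{H\subseteq X,\ H\text{ of level}<j}\Phi_H,\qquad Y_X=Z_Xe^{-E_X}-1.$$
Both functions are analytic for $|t|<e^{2\tau}$.

\ite For $|t|\leq 1$, the function $\log(1+Y_X)$ is the sum of the $\Phi_H$ over the droplets $H\subseteq X$ of level $j$. By Lemma~\ref{lem:peierls} and \eqref{eq:sum}, its modulus is at most $2^{dj}e^{-20s_j}$. Hence $|Y_X|\leq e^{-10s_j}$.

\ite For $1\leq|t|<e^{2\tau}$, we compare $t$ with $t^*=1/\bar t$. Each root $\zeta$ of $Z_X$ has $|\zeta|>1$, so $|t-\zeta|\leq|t|\,|t^*-\zeta|$. As $Z_X$ has degree $L^d|X|$, for small $a$ we get
$$|Z_X(t)|\leq\exp(2aL^ds_j)\,|Z_X(t^*)|\leq e^{s_j/4}|Z_X(t^*)|.$$
If $H$ has level $i$ with $j_1\leq i<j$, then $|\Phi_H(t)-\Phi_H(t^*)|\leq C2^{i-j}\eps_1^{|\Gamma|}$, with an absolute constant $C$. This is immediate for $i=j-1$, and follows from Cauchy's estimate for smaller $i$. Therefore
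$$|E_X(t)-E_X(t^*)|~\leq~Cs_j\Big(C_*a+\sum_{i\geq j_1}2^ie^{-20s_i}\Big)~\leq~s_j/4.$$
Together with the first point, these bounds give $|Y_X(t)|\leq e^{s_j}$.

\ite By the three circles theorem, $|Y_X|\leq e^{-7s_j/4}\leq 1/2$ for $|t|\leq e^{3\tau/2}$. Now let $H$ have level $j$. For every $\Gamma'\subseteq\Gamma$, the set $H\setminus\Gamma'$ is full, and
$$\Phi_H=\sum_{\Gamma'\subseteq\Gamma}(-1)^{|\Gamma'|}\log\big(1+Y_{H\setminus\Gamma'}\big).$$
Indeed, the terms $E_{H\setminus\Gamma'}$ cancel, because $H$ is the only droplet which lies in $H$ and contains $\Gamma$. Hence $\Phi_H$ is analytic and bounded by $2^{|\Gamma|}$ for $|t|\leq e^{3\tau/2}$. It is bounded by $\eps^{|\Gamma|}$ for $|t|\leq 1$. A second use of the three circles theorem bounds it by $(2\eps^{1/3})^{|\Gamma|}$ for $|t|\leq e^\tau$.
\findem

\titre{Cluster integrals.} By \eqref{eq:bn}, \eqref{eq:mayer} and \eqref{eq:Phi}, the number $L^db_nz_c^n$ is the sum of the coefficients of $t^n$ in the functions $\Phi_H$, taken over droplets modulo translations by $L\ZZ^d$. Cauchy's estimate, Lemma~\ref{lem:beyond} and \eqref{eq:sum} give
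$$|b_n|z_c^n~\leq~Ce^{-cn}+\sum_{j\geq j_1}\exp\big(-20\cdot 2^{(d-1)j}-an2^{-j}\big).$$
For every $j$, either $2^{(d-1)j}$ or $n2^{-j}$ is at least $n^{(d-1)/d}$. Inequality \eqref{eq:main} follows.

\titre{Lee--Yang zeros.} By \eqref{eq:fourier} and \eqref{eq:main}, the measure $\mu$ has the density
$$g(\theta)=\frac{1}{2\pi}\Big(1-2\sum_{n\geq 1}n\,b_nz_c^n\cos n\theta\Big).$$
This series can be differentiated term by term, and
$$|g^{(j)}|\leq C\sum_{n\geq 1}n^{j+1}\exp\big(-cn^{(d-1)/d}\big)\leq C^{j+1}(j!)^{d/(d-1)}.$$
For $|t|<1$, the function $1-2\sum_nnb_nz_c^nt^n$ is the limit of $m_0=(1-R_0)/(1+R_0)$ as the vessel increases to $\ZZ^d$. Indeed, the Taylor coefficients converge by \eqref{eq:mayer}, and $m_0$ is bounded by \eqref{eq:Rstar}. Inequality \eqref{eq:Rstar} also gives $m^*\leq\mathrm{Re}\,m_0\leq 1/m^*$. Letting $|t|$ tend to 1 yields $m^*\leq 2\pi g\leq 1/m^*$, which proves part (b).

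\titre{Correlations.} We may assume that the vessel $X$ is full, by adding sites of zero activity. We showed in Section~\ref{sec:domination} that $Z_X\neq 0$. For distinct sites $x$ and $y$,
$$\av{n_x;n_y}=\frac{e^{\Delta}-1}{(1+R_x)(1+R_y)},\qquad\text{where }\Delta=(1-\pi_x)(1-\pi_y)\log Z_X.$$
By \eqref{eq:Rstar}, both $\Delta$ and the inverse of the denominator are bounded. In the expansion \eqref{eq:Phi}, only droplets containing both $x$ and $y$ contribute to $\Delta$, and each contributes at most $4\sup|\Phi_H|$. Such droplets have $|\Gamma|\geq|x-y|/L$. Lemma~\ref{lem:peierls} and the inequality $K\eps<1/2$ then give $|\Delta|\leq Ce^{-c|x-y|}$. The case $x=y$ follows directly from \eqref{eq:Rstar}. This proves part (c), and with it Theorem~\ref{thm:main}.

\begin{thebibliography}{99}\small
\bibitem{Asano} T. Asano. Theorems on the partition functions of the Heisenberg ferromagnets. \emph{J. Phys. Soc. Japan}, 29, 1970.
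\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de probabilit\'es XIX}. Springer, 1985.
\bibitem{Bernardi} O. Bernardi. Solution to a combinatorial puzzle arising from Mayer's theory of cluster integrals. \emph{S\'em. Lothar. Combin.}, 59, 2008.
\bibitem{BBCKK} M. Biskup, C. Borgs, J.~T. Chayes, L.~J. Kleinwaks and R. Koteck\'y. Partition function zeros at first-order phase transitions: a general analysis. \emph{Comm. Math. Phys.}, 251, 2004.
\bibitem{Bodineau} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields}, 132, 2005.
\bibitem{CM} O. Couronn\'e and R.~J. Messikh. Surface order large deviations for 2D FK-percolation and Potts models. \emph{Stochastic Process. Appl.}, 113, 2004.
\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, 186, 2023.
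\bibitem{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.}, 374, 2020.
\bibitem{Fisher} M.~E. Fisher. The theory of condensation and the critical point. \emph{Physics}, 3, 1967.
\bibitem{FP} S. Friedli and C.-E. Pfister. On the singularity of the free energy at a first order phase transition. \emph{Comm. Math. Phys.}, 245, 2004.
\bibitem{Grimmett} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GPPS} T.~S. Gunaratnam, C. Panagiotis, R. Panis and F. Severo. Supercritical sharpness for Ising double random currents. arXiv:2610.20583, 2026.
\bibitem{Isakov} S.~N. Isakov. Nonanalytic features of the first order phase transition in the Ising model. \emph{Comm. Math. Phys.}, 95, 1984.
\bibitem{KG} P.~J. Kortman and R.~B. Griffiths. Density of zeros on the Lee--Yang circle for two Ising ferromagnets. \emph{Phys. Rev. Lett.}, 27, 1971.
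\bibitem{LP} J.~L. Lebowitz and O. Penrose. Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems. \emph{Comm. Math. Phys.}, 11, 1968.
\bibitem{LY} T.~D. Lee and C.~N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.}, 87, 1952.
\bibitem{Mayer} J.~E. Mayer and M.~G. Mayer. \emph{Statistical Mechanics}. Wiley, 1940.
\bibitem{Pisztora} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields}, 104, 1996.
\bibitem{Ruelle} D. Ruelle. Extension of the Lee--Yang circle theorem. \emph{Phys. Rev. Lett.}, 26, 1971.
\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141, 2013.
\end{thebibliography}

\end{document}
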